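\documentclass[reqno]{amsart}

\usepackage{amssymb}
\usepackage[utf8]{inputenc}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}
\theoremstyle{remark}
\newtheorem{claim}{Claim}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\D}{\Delta}
\newcommand{\gE}{\gamma_{\mathrm E}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Str}{\operatorname{Str}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\str}{\operatorname{str}}
\newcommand{\dom}{\operatorname{dom}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\rank}{\operatorname{rank}}

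\title{A Cheeger-M\"uller theorem on piecewise flat pseudomanifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a Cheeger-M\"uller theorem for compact piecewise flat pseudomanifolds of arbitrary dimension and depth. It holds for the minimum and maximum ideal boundary conditions, with coefficients in any flat bundle on the regular part. The Ray-Singer norm is shown to equal a cellular norm, whose local factors are computed from the spectra of the links. The proof uses Witten's perturbation on the normal cones and on a cubical model of the space.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}\label{s:intro}

Let $X$ be a finite simplicial complex of pure dimension $n\ge1$ in which every $(n-1)$-simplex is a face of one or two $n$-simplices. Thus $X$ is a compact pseudomanifold, possibly with boundary; nothing else is assumed about its links. A piecewise flat metric $g$ on $X$ consists of Euclidean metrics on the simplices that agree on common faces. The open $n$-simplices, together with the open $(n-1)$-simplices not contained in the boundary, form a flat manifold $M$, the regular part of $X$.

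Let $F$ be a flat complex vector bundle on $M$, and let $h$ be a Hermitian metric on $F$ that is parallel on each open $n$-simplex. Since $h$ is allowed to jump across the faces, every $F$ has such a metric. The $F$-valued de~Rham complex of $M$ has a minimum and a maximum ideal boundary condition (i.b.c.), $d_{\min}$ and $d_{\max}$. We fix either of them, denote it by $d$, and write $\D$ for its Laplacian and $H^*(X)$ for its cohomology. When $X$ has no boundary and $F$ is trivial, this is the intersection cohomology with one of the two middle perversities \cite{Cheeger1980,CGM}.

The harmonic forms define a norm $|\cdot|$ on the line $\det H^*=\bigotimes_q(\det H^q)^{(-1)^q}$. The Ray-Singer norm \cite{RaySinger} is
\begin{equation}\label{RS}
  \|\cdot\|=e^{-\zeta'(0)/2}\,|\cdot|\;,\qquad\zeta(z)=\sum_q(-1)^q\,q\sum_\lambda\lambda^{-z}\;,
\end{equation}
where $\lambda$ runs in the positive eigenvalues of $\D$ on $q$-forms. On a closed manifold with unitary coefficients, it equals the Reidemeister norm, by the theorem of Cheeger and M\"uller \cite{Cheeger1979,Muller1978}. The problem of extending that theorem to pseudomanifolds goes back to A.~Dar \cite{Dar}. We solve it for piecewise flat metrics.

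Write $|\sigma|$ for the dimension of a simplex $\sigma$. The geometry of $X$ along $\sigma$ is described by:
\begin{itemize}
\item the normal cone $C_\sigma$, a Euclidean cone of dimension $n-|\sigma|$ with radial function $\rho$;
\item the link $L_\sigma=\{\rho=1\}\subset C_\sigma$, a piecewise spherical pseudomanifold; and
\item the tangent cone $T_\sigma=\R^{|\sigma|}\times C_\sigma$.
\end{itemize}
All of them inherit $F$, $h$ and the choice of i.b.c. As in the work of \'Alvarez L\'opez and Calaza \cite{AC}, the de~Rham complex of a cone will be perturbed, in the sense of Witten \cite{Witten}, by the function $\rho^2/2$. Equivalently, the measure is multiplied by $e^{-s\rho^2}$, where $s>0$.

For a cone $C$ of dimension $m$ with link $L$, let $a_q=\frac m2-q$ and $b_q=\dim H^q(L)$. Call a degree $q$ \emph{low} if $q<\frac{m-1}2$, or if $q=\frac{m-1}2$ and $d=d_{\max}$. Set
\begin{gather*}
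  Z_L(z)=\sum_q(-1)^q\sum_\lambda\Big(2\sqrt{\lambda+a_q^2}-2a_q\Big)^{-z}\;,\\
  c_q=\begin{cases}
    \log\big(\Gamma(a_q)/\sqrt{2\pi}\big)&\text{if $q$ is low}\\
    \log\big(2^{1-2a_q}\,\Gamma(1-a_q)/\sqrt{2\pi}\big)&\text{otherwise}\;,
  \end{cases}
\end{gather*}
where $\lambda$ runs in the eigenvalues of the Laplacian of $L$ on exact $q$-forms. The first result provides the two sides of the comparison.

\begin{thm}\label{t:local}
\begin{itemize}
\item[(i)] The Laplacian of $X$ has a discrete spectrum, and $\zeta$ has a meromorphic continuation that is regular at $0$. Hence \eqref{RS} defines a norm $\|\cdot\|_X$.
\item[(ii)] The same holds for the Witten Laplacian of every normal cone $C$, with a continuation to $\Re z>-1$. The resulting norm $\|\cdot\|_C$ on $\det H^*(C)$ does not depend on $s$.
\item[(iii)] Suppose that $C$ is neither a point nor a line. Then $H^q(C)=H^q(L)$ if $q$ is low, and $H^q(C)=0$ otherwise. The function $Z_L$ is regular at $0$, and
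\[
  \log\|\mu\|_C=\log|\mu|_L-\frac12Z_L'(0)+\frac12\sum_q(-1)^q\,b_q\,c_q\;,
\]
where $|\cdot|_L$ is defined by the harmonic forms of $L$.
\end{itemize}
\end{thm}

If $C$ is a point, then $\|\cdot\|_C$ is defined by $h$. If $C$ is a line, it is defined by the mean of the two values of $h$. For trivial coefficients on a Witt space, Theorem~\ref{t:local}-(i) is due to Cheeger \cite{Cheeger1980,Cheeger1983}.

The space $H^*(C_\sigma)$ is the local cohomology of $X$ at the points of the open simplex $\sigma$. So the triangulation gives an isomorphism, canonical up to sign (Section~\ref{s:cellular}),
\begin{equation}\label{iso}
  \det H^*(X)\cong\bigotimes_\sigma\big(\det H^*(C_\sigma)\big)^{(-1)^{|\sigma|}}\;.
\end{equation}
It does not depend on the metrics. The following is the main theorem.

\begin{thm}\label{t:CM}
For every compact piecewise flat pseudomanifold, every flat bundle $F$ with a metric $h$ as above, and either i.b.c., the isomorphism~\eqref{iso} is an isometry with respect to $\|\cdot\|_X$ and the norms $\|\cdot\|_{C_\sigma}$.
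\end{thm}

For instance, suppose that $F$ extends to a unitary flat bundle on $X$, with $h$ parallel. Choose a generator $o_\sigma$ of each line $\det H^*(C_\sigma;\C)$. These generators and the orthonormal frames of $F$ define a combinatorial norm $\|\cdot\|_R$ via~\eqref{iso}. It is the Reidemeister norm if $X$ is a PL manifold, $d=d_{\max}$ and $o_\sigma=1$. Theorem~\ref{t:CM} then reads
\begin{equation}\label{unitary}
  \log\frac{\|\cdot\|_X}{\|\cdot\|_R}=\rank F\cdot\sum_\sigma(-1)^{|\sigma|}\log\|o_\sigma\|_{C_\sigma}\;,
\end{equation}
and each term on the right is given by Theorem~\ref{t:local}-(iii). These terms cannot be omitted, nor replaced by topological invariants: their sum already depends on the metric when $X$ is the $3$-sphere (Example~\ref{ex:sphere}).

The proof rests on the main idea of \cite{AC}. Witten's perturbation makes the spectrum of a cone discrete, and splits its complex into one-dimensional pieces solved by the Dunkl harmonic oscillator \cite{AC2}; a global problem is then reduced to the cones by finite propagation speed and induction on the depth. In \cite{AC}, this gives Morse inequalities, which involve the zero modes of the cones. Here all of their eigenvalues are used. The reduction is made exact by two inclusion-exclusion identities, one on simplices and one on cubes. A summary is given in Section~\ref{s:outline}, and some routine proofs are deferred to Appendix~\ref{a:proofs}.

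On smooth manifolds, the Cheeger-M\"uller theorem was extended to unimodular bundles by M\"uller \cite{Muller1993}, and to all flat bundles by Bismut and Zhang \cite{BZ}. The use of Witten's perturbation for this purpose is due to \cite{BZ}. The idea of cancelling unknown terms against a model space, which we apply to the circle, appears in \cite{BFK,Braverman}. Boundaries and finite group actions are treated in \cite{LR,Luck,BM}.

For singular spaces, the torsion of a bounded cone over a closed manifold was computed by Vertman \cite{Vertman} and by Hartmann and Spreafico \cite{HS}. Lesch proved a gluing formula \cite{Lesch}, and Mazzeo and Vertman studied the dependence on an edge metric \cite{MV}. The closest results to Theorem~\ref{t:CM} are those of Ludwig \cite{Ludwig}, for isolated conical singularities, and of Albin, Rochon and Sher \cite{ARS}, for wedge singularities of depth one under an acyclicity condition on the links. The idea of norming the local cohomology by the torsion of a model Witten Laplacian is Ludwig's. To our knowledge, no comparison theorem was known in higher depth, apart from products and finite quotients.

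The metrics in \cite{Ludwig,ARS} may be curved, so those theorems are not special cases of ours. We do not treat curved iterated conic metrics. It would be interesting to do so, beginning with simplices of constant curvature.

\section{Outline of the proofs of the main theorems}\label{s:outline}

Every Ray-Singer norm is handled as the finite part, when $t\to0$, of a cut-off norm that only involves heat times $\ge t$. The variation of the cut-off norm is an exact heat supertrace (Section~\ref{s:Hilbert}).

\subsection{The local analysis}
(Sections~\ref{s:cone}--\ref{s:proof local}.) The spectrum of a perturbed cone is known in terms of its link. In the alternating sum that defines $\zeta$, the radial quantum number telescopes, which leaves $Z_L$. The small time expansions come from writing the heat density on a simplex as a sum of terms concentrated along its faces.

\subsection{Independence of the metric}
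(Section~\ref{s:variation}.) When $g$ varies, both sides of~\eqref{iso} vary by heat supertraces. By Gram's relation for the tangent cones of a simplex, the alternating sum over the cones retains only the terms concentrated at the vertices. These also give the constant term of the supertrace on $X$. So the defect in Theorem~\ref{t:CM} does not depend on $g$.

\subsection{The cubical case}
(Sections~\ref{s:cubical} and~\ref{s:proof CM}.) We can therefore assume that $X$ is made of unit cubes. It then carries a Morse function which is everywhere a sum of functions of one variable and the model function of a normal cone. For any value of the Witten parameter, the heat traces of $X$ are polynomials in those of the cones, the circle and the line, up to an exponentially small error. We evaluate the defect when the parameter is large, and then move the parameter to zero.

\section{Preliminaries on Hilbert complexes}\label{s:Hilbert}

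We use the terminology of \cite{BL}. For a Hilbert complex, let $D=d+d^*$ and $\D=D^2$, let $N$ be the degree operator, and let $\Str=\Tr((-1)^N\,\cdot\,)$. The Euler characteristic is denoted by $\chi$. The complex is called \emph{tame} if the inclusion of $\dom D$ in the Hilbert space belongs to some Schatten class. This means that $\D$ has a discrete spectrum whose $k$th eigenvalue grows at least like a positive power of $k$. Tameness is preserved by isomorphisms \cite[Lemma~2.17]{BL} and tensor products.

Each of our complexes has a dimension $m$, which is that of the underlying space. Let $E(x)=\int_x^\infty e^{-u}\,du/u$, so that $E(x)=-\log x-\gE+O(x)$ as $x\to0$, where $\gE$ is Euler's constant. For a tame complex and $t>0$, define the \emph{cut-off norm} on $\det H^*$ by
\begin{equation}\label{cutoff}
  \log\|\mu\|_t=\log|\mu|-\frac12\sum_q(-1)^q\Big(q-\frac m2\Big)\Big(\sum_\lambda E(t\lambda)-(\log t+\gE)\dim H^q\Big)\;,
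\end{equation}
with $\lambda$ as in~\eqref{RS}. Then
\[
  \theta(t):=2t\,\partial_t\log\|\mu\|_t=\Str\big((N-\tfrac m2)\,e^{-t\D}\big)\;.
\]
A function of $t$ is said to have \emph{finite part} $c$ if it equals $c+o(1)$ plus a finite linear combination of negative powers of $t$, as $t\to0$.

\begin{lem}\label{l:cutoff}
\begin{itemize}
\item[(i)] Suppose that $\theta(t)$ is a finite linear combination of negative powers of $t$ plus $O(t^\delta)$, with $\delta>0$. Then $\zeta$ is meromorphic on $\Re z>-\delta$ and regular at $0$, and $\log\|\mu\|_t$ has finite part $\log\|\mu\|$.
\item[(ii)] On a tensor product, $\log\|\mu'\otimes\mu''\|_t=\chi''\log\|\mu'\|_t+\chi'\log\|\mu''\|_t$, where $\mu'\otimes\mu''$ is defined by the K\"unneth formula.
\item[(iii)] Let $\langle A_u\,\cdot\,,\cdot\,\rangle$ be a family of equivalent graded scalar products on a tame complex, with $A_u$ smooth in the operator norm. Then
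\[
  \partial_u\log\|\mu\|_t=\tfrac12\Str(Qe^{-t\D})\;,\qquad Q=A_u^{-1}\,\partial_uA_u\;.
\]
\end{itemize}
\end{lem}

\begin{ex}\label{ex:line}
On the circle $S=\R/\Z$, the element $o=1\otimes[dx]^{-1}$ has $|o|=1$, and $\det'\D=1$ on $1$-forms. On $\R$ with the weight $e^{-sx^2}$, the positive eigenvalues in each degree are $2sk$ ($k\ge1$). Their regularized product is $\sqrt{\pi/s}=|1|^2$. Hence
\[
  \|o\|_S=\|1\|_\R=1\;.
\]
Lemma~\ref{l:cutoff}-(i) applies in both cases, because $\theta(t)=-(4\pi t)^{-1/2}+O(t^\infty)$ on $S$, and $\theta(t)=-\frac12\coth st$ on $\R$.
\end{ex}

\section{Preliminaries on piecewise flat spaces}\label{s:spaces}

By a \emph{space} we mean one of the following, with a weight $e^{-2sf}$, where $s\ge0$:
\begin{itemize}
\item $X$ or $S$, with a Lipschitz function $f$;
\item a cone $\R^j\times C_\sigma$, with $f=\rho^2/2$, where $\rho$ is its radial function; or
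\item a product of these with copies of $S$, where $f$ is the sum of the functions of the factors.
\end{itemize}
The operator $d_{\max}$ is the distributional derivative in the weighted $L^2$ space of the regular part. The operator $d_{\min}$ is the closure of its restriction to the forms with compact support in the regular part. Multiplication by $e^{-sf}$ is a unitary equivalence with Witten's complex $d+s\,df\wedge$ in the unweighted $L^2$ space. We use this second picture when different values of $s$ are compared.

The following standard facts will be used freely.
\begin{itemize}
\item[(a)] The domains are invariant by bi-Lipschitz homeomorphisms and by changes of $h$. They do not change if a polyhedron of codimension $\ge2$ is removed from the regular part. (For $d_{\min}$, cut off the test forms logarithmically near that polyhedron; the case of $d_{\max}$ follows by duality.) In particular, they are invariant by subdivision.
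\item[(b)] Any bounded Lipschitz function $\psi$ preserves $\dom d$ and $\dom d^*$, and $[D,\psi]$ is a bundle endomorphism of norm $|d\psi|$. Thus both domains are defined by local conditions, together with square integrability.
\item[(c)] The complex of a product is the tensor product of the complexes of the factors \cite[Lemma~3.6]{BL}.
\end{itemize}

Let $\LL$ be the complex of sheaves on $X$ whose sections are the forms that belong locally to $\dom d$. It is soft by (b), its complex of global sections is $\dom d$, and it does not depend on $g$ or $h$.

\section{Witten's perturbation on a cone}\label{s:cone}

In this section $s>0$.

\subsection{The spectrum}

\begin{prop}\label{p:spectrum}
Let $C$ be a cone of dimension $m$, other than a point or a line, whose link $L$ is tame. Its complex is the Hilbert direct sum of the following subcomplexes.
\begin{itemize}
\item[(i)] One, in degrees $q$ and $q+1$, for each element $\gamma$ of an orthonormal basis of harmonic $q$-forms of $L$. If $q$ is low, its cohomology is spanned by $\gamma$, and its positive eigenvalues in each degree are $4sk$ \textup($k\ge1$\textup). Otherwise it is acyclic, with eigenvalues $4s(k+1-a_q)$ \textup($k\ge0$\textup).
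\item[(ii)] An acyclic one, in degrees $q-1$, $q$ and $q+1$, for each element of an orthonormal basis of exact eigenforms of $L$ of degree $q$. If $\lambda$ is the eigenvalue and $\omega=\sqrt{\lambda+a_q^2}-a_q$, then its eigenvalues are $s(4k+2\omega)$ in degree $q-1$, and $s(4k+4+2\omega)$ in degree $q+1$ \textup($k\ge0$\textup). Both sequences occur in degree $q$.
\end{itemize}
Every eigenform $v$ of $C$ is a finite sum of square integrable terms $\rho^c\alpha$ and $\rho^c\,d\rho\wedge\alpha$, with $\alpha$ an $L^2$ form on $L$. If $\D v=\lambda v$, then $s^2\|\rho v\|^2\le(\lambda+ms)\|v\|^2$.
\end{prop}

\begin{proof}
For trivial coefficients, this is contained in \cite[Sections~8,~11 and~12]{AC}. The link enters there only through its Hodge decomposition, as we now recall. Over a compact interval of values of $\rho$, the complex is isomorphic to the tensor product of the complex of $L$ with that of the interval. Consider the projection of the complex of $L$ onto a harmonic form, or onto an exact eigenform and its coexact primitive. It induces an orthogonal projection on $C$, which commutes with $d$ and does not enlarge supports in $\rho$. So the complex of $C$ is the direct sum of the minimum, respectively maximum, extensions of complexes of ordinary differential operators on $\R_+$.

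These radial complexes depend only on $m$, $q$, $\lambda$ and $s$, and they are the ones solved in \cite{AC}. Case (i) is given by its Sections~11.1, 11.2 and~12.1. Case (ii) is given by its Sections~11.3, 11.4 and~12.2, the eigenvalues of degree $q$ being determined by acyclicity. In suitable orthonormal frames, each radial Laplacian is a direct sum of operators $-d^2/d\rho^2+c\rho^{-2}+s^2\rho^2+s(2N-m)$. Their eigenfunctions are the Laguerre functions $\rho^{\alpha+1/2}L_k^\alpha(s\rho^2)e^{-s\rho^2/2}$, with $\alpha>-1$. For those functions, the mean value of $s^2\rho^2$ is half of $\lambda-s(2N-m)$. The last assertions follow.
\end{proof}

If $C$ is a line, let $h_\pm$ be the values of $h$ on its two halves. The eigenforms of degree $0$ are the products of the even Hermite polynomials with parallel sections, and of the odd ones with $h_\pm^{-1}e$, for $e$ constant. Thus the spectrum is that of $\R$ with multiplicity $\rank F$, and the last assertions of Proposition~\ref{p:spectrum} still hold. By Example~\ref{ex:line}, $\|\cdot\|_C$ is defined by $(h_++h_-)/2$.

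\begin{cor}\label{c:tame}
The complexes of $X$, of the links, and of the cones with $s>0$ are tame. On each space, for $j$ large and $0<t\le1$, there is some $K$ such that
\begin{equation}\label{poly}
  \Tr\big((1+|f|)(1+t\D)^{-j}\big)\le K\,(s+1/s)^K\,t^{-K}\;.
\end{equation}
On $X$ and $S$, one can replace $s+1/s$ with $s+1$ and allow $s=0$.
\end{cor}

\begin{proof}
We use induction on $n$. A link is bi-Lipschitz to a piecewise flat pseudomanifold of smaller dimension, or it is finite. So it is tame, and then so are the cones, by Proposition~\ref{p:spectrum}. Take a finite Lipschitz partition of unity of $X$ subordinated to conical neighborhoods. It factorizes the inclusion $\dom D\to L^2$ through the corresponding inclusions for the tangent cones with $s=1$. Hence $X$ is tame.

On a compact space, the perturbation changes $D$ by an operator of norm $O(s)$. On a cone, the eigenvalues are proportional to $s$, and $\rho^2$ is controlled by Proposition~\ref{p:spectrum}. This gives~\eqref{poly}.
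\end{proof}

\subsection{Local cohomology}

The harmonic forms $\gamma$ of a cone do not depend on $s$. They are invariant by every map that preserves the rays from the vertex. The harmonic forms of $T_\sigma$ are the pull-backs of those of $C_\sigma$.

\begin{lem}\label{l:stalk}
For any point $x$ of the open simplex $\sigma$, restriction defines an isomorphism of $H^*(C_\sigma)=H^*(T_\sigma)$ onto the cohomology of the stalk $\LL_x$.
\end{lem}

\begin{proof}
Let $\Phi$ be a radial homeomorphism of $T_\sigma$ onto a small ball $\{\rho<r\}$, given by a smooth change of $\rho$ that is the identity near $0$ and equals $r-1/\rho$ for large $\rho$. Its distortion grows polynomially. So $\Phi^*$ maps the sections of $\LL$ on the closed ball into the weighted domain, without changing their germs. This proves surjectivity. If a harmonic form $\gamma$ equals $d\beta$ on the ball, then $\gamma=\Phi^*\gamma=d\Phi^*\beta$, so $\gamma=0$.
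\end{proof}

The forms $\gamma$ are invariant by translations along $\sigma$. Hence the cohomology sheaves of $\LL$ are constant on the open simplex $\sigma$. Their stalk $\HH_\sigma\cong H^*(C_\sigma)$ does not depend on the metrics.

\subsection{Variation of the cut-off norm}

Fix the linear structure of a cone, and let its piecewise flat metric and the parameter $s$ depend smoothly on $u$. Let $Q$ be the logarithmic derivative of the pointwise scalar product of forms, including the volume element and the weight. It has quadratic growth, so Lemma~\ref{l:cutoff}-(iii) does not apply directly.

\begin{lem}\label{l:variation cone}
We still have $\partial_u\log\|\mu\|_t=\frac12\Str(Qe^{-t\D})$.
\end{lem}

\begin{proof}
We compute at $u=0$. Let $\Phi_u$ be the map that is linear on each ray and satisfies $s_u\,\rho_u^2\circ\Phi_u=s_0\,\rho_0^2$. It is bi-Lipschitz and it matches the weights. So it transports the scalar products to a smooth family of equivalent scalar products $\langle\ ,\ \rangle'_u$ on the complex for $u=0$. The identification of the cohomologies is respected, because $\Phi_u^*\gamma=\gamma$. Lemma~\ref{l:cutoff}-(iii) gives the formula with the bounded operator $Q'$ of this family.

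For an eigenform $v$, the curve $\Phi_u^*v$ is differentiable in $L^2$, by the description of $v$ in Proposition~\ref{p:spectrum}. Let $\dot v$ be its derivative. From $\langle v,v\rangle_u=\langle\Phi_u^*v,\Phi_u^*v\rangle'_u$, we get
\[
  \langle Qv,v\rangle=\langle Q'v,v\rangle+2\Re\langle\dot v,v\rangle\;.
\]
Let $P_\lambda$ be the projection onto an eigenspace. Differentiating $\langle\Phi_u^*dv,w\rangle=\langle\Phi_u^*v,d^*w\rangle$ shows that $v\mapsto P_\lambda\dot v$ is a chain map of that eigenspace. Its supertrace vanishes if $\lambda>0$, because the eigenspace is acyclic. If $\lambda=0$, then $\dot v=0$. Hence $Q$ and $Q'$ have the same supertrace on each eigenspace.
\end{proof}

\section{The cellular norm}\label{s:cellular}

Here $X$ may be decomposed into any convex Euclidean polytopes, called cells, so that $h$ is parallel on those of dimension $n$. For an open cell $\sigma$, Lemma~\ref{l:stalk} gives $H_c^q(\sigma;\LL)=\HH_\sigma^{q-|\sigma|}$, once $\sigma$ is oriented. Remove the open cells from $X$ one at a time, so that the remainder is always closed. The long exact sequences then define the isomorphism~\eqref{iso} \cite{KM}. Up to sign, it does not depend on the order. Indeed, two orders differ by transpositions of consecutive cells neither of which is a face of the other, and the corresponding extensions split. The norm on $\det H^*(X)$ obtained from the norms $\|\cdot\|_{C_\sigma}$ will be called the \emph{cellular norm}.

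\begin{lem}\label{l:subdivision}
The cellular norm is invariant by subdivision.
\end{lem}

\begin{proof}
If a new open cell $\sigma'$ is contained in $\sigma$, then $C_{\sigma'}=\R^{|\sigma|-|\sigma'|}\times C_\sigma$. So both cones define the same norm on $\det\HH_\sigma$, by Lemma~\ref{l:cutoff}-(ii) and Example~\ref{ex:line}. The cells $\sigma'\subset\sigma$ compute $H_c^*(\sigma;\LL)$ through an integral cochain complex tensored with $\HH_\sigma$. The cohomology of that integral complex is one copy of $\Z$, so it maps the generator given by the cells to a generator, up to sign. Now remove the new cells in groups, according to the cell $\sigma$ that contains them.
\end{proof}

We also need a concrete form of~\eqref{iso}. Let $\FF^j\subset\dom d$ be the subcomplex of forms that vanish near the $(j-1)$-skeleton. Since $\LL$ is soft, $\FF^j/\FF^{j+1}$ computes $\bigoplus_{|\sigma|=j}H_c^*(\sigma;\LL)$. Choose bases of harmonic forms $\gamma$ of the cones $C_\sigma$. The class corresponding to $(\sigma,\gamma)$ is represented by any $a_{\sigma,\gamma}\in\FF^j$ that vanishes near the other $j$-cells and equals $\omega\wedge\gamma$ near $\sigma$, where $\omega$ is a compactly supported $j$-form on $\sigma$ with integral $1$.

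\begin{lem}\label{l:model}
There are forms $e_{\sigma,\gamma}\in a_{\sigma,\gamma}+\FF^{|\sigma|+1}$ that span a subcomplex $\EE$. For any such forms, $\EE\hookrightarrow\dom d$ is a quasi-isomorphism, and~\eqref{iso} is the composite of $\det H^*(X)\cong\det\EE$ with the isomorphism defined by $e_{\sigma,\gamma}\mapsto\gamma$.
\end{lem}

\begin{proof}
Use descending induction on $j$, assuming that the forms with $|\sigma|>j$ span a subcomplex quasi-isomorphic to $\FF^{j+1}$. If $|\sigma|=j$, then $da_{\sigma,\gamma}$ is a cocycle of $\FF^{j+1}$. So it equals $e+db$, with $e$ in that subcomplex and $b\in\FF^{j+1}$. Take $e_{\sigma,\gamma}=a_{\sigma,\gamma}-b$. The inclusion of $\EE$ is a quasi-isomorphism on each graded quotient, and therefore it identifies all the long exact sequences involved.
\end{proof}

\section{Heat densities}\label{s:densities}

\subsection{Locality}

The \emph{heat density} of a space is the locally integrable field $k^{s,t}$ of endomorphisms of $\bigwedge T^*M\otimes F$ determined by
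\[
  \Tr(Ae^{-t\D})=\int\tr(A\,k^{s,t})\;,
\]
for all bounded bundle endomorphisms $A$ with bounded support. The integral is taken with the unweighted volume. For cones with $s=0$, the existence of $k^{s,t}$ is part of the following lemma.

\begin{lem}\label{l:locality}
\begin{itemize}
\item[(i)] On a cone, for $j$ large, the trace of $1_{\{\rho\le R\}}(1+\D)^{-j}1_{\{\rho\le R\}}$ is bounded by a polynomial in $R$, uniformly for $0\le s\le1$. Moreover $k^{s,1}\to k^{0,1}$ in $L^1_{\mathrm{loc}}$ as $s\to0$.
\item[(ii)] Suppose that two spaces, with all of their data, are identified on an open set $U$. Let $w\ge0$ be a function whose support is at distance $\ge r\ge\sqrt t$ from the complement of $U$ in both spaces. Then, for all $j$,
\[
  \int w\,|k^{s,t}-k'^{\,s,t}|\le K_j\,e^{-cr^2/t}\,\big(\Tr(w(1+t\D)^{-j})+\Tr(w(1+t\D')^{-j})\big)\;,
\]
where $c>0$ is universal.
\end{itemize}
\end{lem}

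On a Euclidean space $W$, the heat density $G_W^{s,t}$ is given by Mehler's formula. It is scalar in each degree, and $G_W^{s,1}$ is bounded uniformly for $0\le s\le1$. Moreover $G_W^{0,t}=(4\pi t)^{-\dim W/2}$. For $s>0$, the function $\str G_W^{s,t}$ is the centered Gaussian probability density with variance $\coth(st)/2s$ in each coordinate.

\subsection{Decomposition along the faces}

Fix an $n$-simplex $\tau$, let $V$ be its space of vectors, and trivialize $F$ on $\tau$ by parallel transport. For a face $\sigma\le\tau$, let $V_\sigma\subset V$ be its space of vectors. For $\sigma\le\sigma'\le\tau$, let $T_\sigma\sigma'\subset V_{\sigma'}$ be the tangent cone of $\sigma'$ along $\sigma$, with its vertex at $0$. Let $[\sigma,\sigma']$ be the characteristic function of the set of vectors whose orthogonal projection to $V_{\sigma'}$ lies in $T_\sigma\sigma'$. Note that $[\sigma,\sigma]=1$.

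Let $k_\sigma^{s,t}$ be the restriction to $T_\sigma\tau$ of the heat density of $T_\sigma$, extended by zero to $V$. Define functions $\nu_\sigma^{s,t}$ on $V$, by descending induction on $\sigma$, so that
\begin{equation}\label{nu}
  k_\sigma^{s,t}=\sum_{\sigma\le\sigma'\le\tau}[\sigma,\sigma']\,\nu_{\sigma'}^{s,t}\;.
\end{equation}
The dependence on $\t$ is omitted from the notation.

Write $x=y+z$, with $y\in V_\sigma$ and $z\in V_\sigma^\perp$. By the K\"unneth formula and induction,
\[
  \nu_\sigma^{s,t}(x)=G_{V_\sigma}^{s,t}(y)\otimes\bar\nu_\sigma^{s,t}(z)
\]
for some function $\bar\nu_\sigma^{s,t}$ on $V_\sigma^\perp$. By dilation, $\nu_\sigma^{s,t}(x)=t^{-n/2}\nu_\sigma^{st,1}(x/\sqrt t)$.

\begin{prop}\label{p:decomposition}
\begin{itemize}
\item[(i)] All moments of $|\bar\nu_\sigma^{s,1}|$ are bounded uniformly for $0\le s\le1$, and $\bar\nu_\sigma^{s,1}\to\bar\nu_\sigma^{0,1}$ in $L^1$ as $s\to0$.
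\item[(ii)] Let $Q$ be a bundle endomorphism on $X$ that is constant on each $n$-simplex. For $s=0$, there are numbers $A_j$ such that
\[
  \Str(Qe^{-t\D})=\sum_{j=1}^nA_j\,t^{-j/2}+\sum_\tau\sum_{v\in\tau}\int_V\str(Q\,\nu_v^{0,1})+O(t^\infty)\;,
\]
where $v$ runs in the vertices of $\tau$.
\item[(iii)] Almost everywhere on $V$, we have $\sum_{\sigma\le\tau}(-1)^{|\sigma|}k_\sigma^{s,t}=\sum_{v\in\tau}\nu_v^{s,t}$.
\end{itemize}
The bounds are uniform when $g$ runs in a compact family of piecewise flat metrics on the given triangulation.
\end{prop}

\begin{proof}
We prove (i) by descending induction on $\sigma$. Remove the common factor $G_{V_\sigma}$ from~\eqref{nu}. This leaves an identity on $V_\sigma^\perp$ for the heat density of $C_\sigma$. Let $K_{\sigma'}=T_\sigma\sigma'\cap V_\sigma^\perp$; these are the faces of the cone $K_\tau$. Take a unit vector $\xi\in V_\sigma^\perp$ and a small conical neighborhood $\Gamma$ of $\xi$, and let $\Gamma_R=\{\,z\in\Gamma\mid R\le|z|\le2R\,\}$. It suffices to show that the $L^1$ norm of $\bar\nu_\sigma^{s,1}$ on $\Gamma_R$ is $O(R^{-\infty})$.

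Suppose that $\sigma'>\sigma$ and $\xi\notin K_{\sigma'}$. On the part of $\Gamma_R$ where $[\sigma,\sigma']=1$, the distance to $V_{\sigma'}$ is the distance to $K_{\sigma'}$, which is $\ge cR$. So the term of $\sigma'$ in~\eqref{nu} has norm $O(R^{-\infty})$ on $\Gamma_R$, by induction. This settles the case $\xi\notin K_\tau$, in which $k_\sigma=0$ on $\Gamma$.

Otherwise, $\xi$ lies in the relative interior of some $K_{\sigma_0}$, with $\sigma_0>\sigma$. The remaining terms are those with $\sigma'\ge\sigma_0$, and they satisfy $[\sigma,\sigma']=[\sigma_0,\sigma']$ on $\Gamma$. Their sum is therefore the heat density of $\R^{|\sigma_0|-|\sigma|}\times C_{\sigma_0}$. This cone agrees with $C_\sigma$, weight included, up to distance $cR$ from $\Gamma_R\cap K_\tau$. So the two heat densities differ by $O(R^{-\infty})$ on $\Gamma_R$, by Lemma~\ref{l:locality}. This proves the bound on the moments. The convergence follows from that bound and Lemma~\ref{l:locality}-(i).

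For (ii), choose a point $p_\sigma$ in each face $\sigma$, and let $\pi_\sigma$ be the orthogonal projection to its affine hull. We assert that the heat density of $X$, restricted to $\tau$ and extended by zero to the affine hull of $\tau$, equals
\[
  \sum_{\sigma\le\tau}1_\sigma(\pi_\sigma x)\,\nu_\sigma^{0,t}(x-p_\sigma)
\]
up to $O(t^\infty)$ in $L^1$. Indeed, near a point $p$, the terms with $p\notin\sigma$ are $O(t^\infty)$ by (i), and all terms are $O(t^\infty)$ outside a neighborhood of $\tau$. If $p$ lies in the open face $\sigma_0$, then the other terms add up to $k_{\sigma_0}^{0,t}(x-p)$ near $p$, by~\eqref{nu}, and Lemma~\ref{l:locality} applies. Now integrate against $Q$. By dilation, the term of $\sigma$ contributes a constant times $\vol(\sigma)\,t^{-|\sigma|/2}$.

By~\eqref{nu}, property (iii) is a consequence of Gram's relation
\begin{equation}\label{Gram}
  \sum_{\sigma\le\sigma'}(-1)^{|\sigma|}\,[\sigma,\sigma']=0\quad\text{a.e.},\quad\text{if }|\sigma'|\ge1\;.
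\end{equation}
To check it, let $\ell_i$ be the linear parts of the barycentric coordinates of $\sigma'$, and let $p_i$ be the characteristic function of $\{\ell_i\ge0\}$. Then $[\sigma,\sigma']=\prod_{i\notin\sigma}p_i$, so the sum is $\prod_ip_i-\prod_i(p_i-1)$. Both products vanish a.e., because $\sum_i\ell_i=0$.

Finally, for a compact family of metrics, the complexes involved are uniformly isomorphic, and the finite coverings used above can be kept fixed locally in the parameter. This gives the uniformity.
\end{proof}

\section{Proof of Theorem~\ref{t:local}}\label{s:proof local}

Let $C=C_\sigma$, of dimension $m$. For a harmonic $q$-form $\gamma$ of the link, with $q$ low,
\begin{equation}\label{gamma}
  |\gamma|_C^2=\tfrac12\,\Gamma(a_q)\,s^{-a_q}\,|\gamma|_L^2\;.
\end{equation}
The eigenvalues are proportional to $s$. So~\eqref{cutoff} shows that $\log\|\mu\|_{C,t}$ depends on $s$ and $t$ only through $st$. This is also true for a line or a point. By Lemma~\ref{l:variation cone},
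\[
  \theta(t)=2s\,\partial_s\log\|\mu\|_{C,t}=-s\,\Str(\rho^2e^{-t\D})\;.
\]

We evaluate the right-hand side with~\eqref{nu}. For $\sigma'\ge\sigma$, let $\beta(\sigma,\sigma')$ be the normalized solid angle of $T_\sigma\sigma'$ in $V_{\sigma'}$, and let $\epsilon_{\sigma'}=\sum_{\tau\ge\sigma'}\int\str\bar\nu_{\sigma'}^{s,t}$. The McKean-Singer formula gives
\[
  \chi(C_\sigma)=\sum_{\sigma'\ge\sigma}\beta(\sigma,\sigma')\,\epsilon_{\sigma'}\;.
\]
By descending induction, the numbers $\epsilon_{\sigma'}$ do not depend on $s$ or $t$. In the term of $\sigma'$, split $\rho^2$ into its parts tangent and normal to $\sigma'$. The first is integrated against a radial Gaussian. The second contributes $O(t)$, by Proposition~\ref{p:decomposition}-(i) and dilation. Hence, as $st\to0$,
\begin{equation}\label{theta}
  \theta(t)=-\frac{\coth st}2\sum_{\sigma'\ge\sigma}(|\sigma'|-|\sigma|)\,\beta(\sigma,\sigma')\,\epsilon_{\sigma'}+O(st)=\frac{A}{st}+O(st)
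\end{equation}
for some constant $A$. By Lemma~\ref{l:cutoff}-(i),
\begin{equation}\label{cone expansion}
  \log\|\mu\|_{C,t}=-\frac{A}{2st}+\log\|\mu\|_C+O(st)\;,
\end{equation}
where $\|\mu\|_C$ does not depend on $s$. This proves (ii).

The spectrum of $X$ is discrete by Corollary~\ref{c:tame}. Proposition~\ref{p:decomposition}-(ii), with $Q=N-\frac n2$, gives a full expansion of its function $\theta$. By parts (i) and (iii) of that proposition, the constant term of this expansion is
\[
  \lim_{t\to0}\sum_\sigma(-1)^{|\sigma|}\theta_{T_\sigma}(t)\;,
\]
taken with $s=1$. This limit is zero, because each $\theta_{T_\sigma}$ has the form $A/t+O(t)$, by~\eqref{theta} and the K\"unneth formula. So Lemma~\ref{l:cutoff}-(i) applies to $X$, which proves (i).

For (iii), take $s=1$ and use Proposition~\ref{p:spectrum}, which gives the cohomology. A subcomplex of the second kind contributes to $\zeta(z)$ the telescoping sum
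\[
  (-1)^q\sum_{k\ge0}\big((4k+2\omega)^{-z}-(4k+4+2\omega)^{-z}\big)=(-1)^q(2\omega)^{-z}\;.
\]
These contributions add up to $Z_L(z)$. A subcomplex of the first kind contributes $(-1)^{q+1}$ times the zeta function of one of the sequences $(4k)_{k\ge1}$ or $(4(k+1-a_q))_{k\ge0}$. These are Hurwitz zeta functions up to the factor $4^{-z}$, so $Z_L$ is regular at $0$. The regularized products of the two sequences are
\[
  \sqrt{\pi/2}\qquad\text{and}\qquad2^{2a_q-1}\sqrt{2\pi}\,/\,\Gamma(1-a_q)\;.
\]
Together with~\eqref{gamma}, they give the constants $c_q$.\qed

\section{Variation of the metric}\label{s:variation}

Fix nonzero elements $\mu_\sigma\in\det\HH_\sigma$, and let $\mu\in\det H^*(X)$ correspond to them by~\eqref{iso}. Theorem~\ref{t:CM} asserts the vanishing of the \emph{defect}
\[
  \log\|\mu\|_X-\sum_\sigma(-1)^{|\sigma|}\log\|\mu_\sigma\|_{C_\sigma}\;.
\]

\begin{prop}\label{p:invariance}
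The defect is the same for all piecewise flat metrics on a given triangulation.
\end{prop}

\begin{proof}
Two such metrics are joined by the segment $g_u=(1-u)g_0+ug_1$. With $s=0$ on $X$ and $s=1$ on the cones, let
\[
  Y(u,t)=\log\|\mu\|_{X,t}-\sum_\sigma(-1)^{|\sigma|}\log\|\mu_\sigma\|_{T_\sigma,t}\;.
\]
The finite part of $Y(u,t)$ is the defect of $g_u$, by Section~\ref{s:proof local}, Lemma~\ref{l:cutoff} and Example~\ref{ex:line}.

On an $n$-simplex $\tau$, let $B=\partial_ug_u$, and let $Q$ be the logarithmic derivative of the scalar product of forms, including the volume element. Both are constant on $\tau$. On every cone $T_\sigma\tau$, the corresponding operator for the weighted scalar product is $Q-B(x,x)$. By Lemma~\ref{l:variation cone}, Proposition~\ref{p:decomposition}-(iii) and dilation,
\begin{align*}
  2\,\partial_u\sum_\sigma(-1)^{|\sigma|}\log\|\mu_\sigma\|_{T_\sigma,t}
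  &=\sum_\tau\sum_{v\in\tau}\int_V\str\big((Q-B(x,x))\,\nu_v^{1,t}\big)\\
  &=\sum_\tau\sum_{v\in\tau}\int_V\str\big((Q-tB(x,x))\,\nu_v^{t,1}\big)\;.
\end{align*}
By Proposition~\ref{p:decomposition}-(i), this is bounded uniformly in $u$, and it converges as $t\to0$ to the constant term in Proposition~\ref{p:decomposition}-(ii). On the other hand, $2\,\partial_u\log\|\mu\|_{X,t}=\Str(Qe^{-t\D})$. Hence
\[
  2\,\partial_uY(u,t)=\sum_{j=1}^nA_j(u)\,t^{-j/2}+r(u,t)\;,
\]
where the $A_j$ and $r$ are bounded, and $r(u,t)\to0$ as $t\to0$. Integrating in $u$, we see that $Y(1,t)-Y(0,t)$ has finite part zero.
\end{proof}

\section{Witten's perturbation on a cubical complex}\label{s:cubical}

In this section, $X$ is a union of unit cubes which are embedded and meet along faces, and $\sigma$ runs in the cubes. Each $C_\sigma$ is a union of orthants. Near the open cube $\sigma$, we have tangential coordinates $y_i\in(0,1)$ and, in each orthant, normal coordinates $x_j\in[0,\frac12)$.

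Choose a smooth even function $\phi$ of period $1$ such that $\phi'>0$ on $(0,\frac12)$, $\phi(x)=x^2/2$ for $|x|\le\frac14$, and $\phi(x)=\phi(\frac12)-\frac12(x-\frac12)^2$ near $\frac12$. On each cube, let $f$ be the sum of the values of $\phi$ at the coordinates. This defines a Lipschitz function on $X$. Near $\sigma$, it equals $\sum_i\phi(y_i)+\rho^2/2$. On $S$ we use $f=\phi$, and on $\R$ we use $f=x^2/2$. All spaces are taken with the same parameter $s>0$. Set
\[
  \kappa=\sum_\sigma(-1)^{|\sigma|-1}\,|\sigma|\,\chi(C_\sigma)\;.
\]

\subsection{A trace formula}

For $0<t\le1$, the symbol $\approx$ means equality up to an error $O\big((s+1/s)^Kt^{-K}e^{-c/t}\big)$, for some $K,c>0$. The operator $e^{-t\D}$ is omitted from the traces in the next statement, and a subscript indicates the space.

\begin{prop}\label{p:trace}
We have
\begin{gather}
  \Tr_X(1)\approx\sum_\sigma\big(\Tr_S(1)-\Tr_\R(1)\big)^{|\sigma|}\,\Tr_{C_\sigma}(1)\;,\label{count}\\
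  \Str_X(f)\approx\sum_\sigma(-1)^{|\sigma|}\Str_{C_\sigma}(f)+\kappa\,\big(\Str_S(f)-\Str_\R(f)\big)\;.\label{str f}
\end{gather}
\end{prop}

\begin{proof}
Let $z=\pm1$, and let $\epsilon$ be a formal variable with $\epsilon^2=0$. For a bounded function $w$ on a space $Y$, put
\[
  \Theta_Y[w]=\Tr\big(z^N\,w\,(1+\epsilon f)\,e^{-t\D}\big)\;,\qquad\Theta_Y=\Theta_Y[1]\;.
\]
This is multiplicative for products of spaces and of functions $w$. Take an even smooth function $0\le\psi\le1$, supported in $[-\frac15,\frac15]$ and equal to $1$ on $[-\frac1{10},\frac1{10}]$, and regard it also as a function on $S$. Let
\[
  A=\Theta_S[1-\psi]\;,\qquad A'=\Theta_\R[1_{\{x>0\}}(1-\psi)]\;,\qquad B_\sigma=\Theta_{C_\sigma}\Big[\prod_j\psi(x_j)\Big]\;.
\]

The functions $\prod_i(1-\psi(y_i))\prod_j\psi(x_j)$ form a partition of unity of $X$ indexed by the cubes $\sigma$. On a fixed neighborhood of the support of each of them, $X$ agrees with $S^{|\sigma|}\times C_\sigma$, including $f$. The same construction gives a partition of unity of $C_\sigma$ indexed by the cubes $\sigma'\ge\sigma$. There the local models are $\R^{|\sigma'|-|\sigma|}\times C_{\sigma'}$. So Lemma~\ref{l:locality}-(ii) and~\eqref{poly} give
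\[
  \Theta_X\approx\sum_\sigma A^{|\sigma|}B_\sigma\;,\qquad
  \Theta_{C_\sigma}\approx\sum_{\sigma'\ge\sigma}A'^{\,|\sigma'|-|\sigma|}B_{\sigma'}\;,\qquad
  \Theta_S-\Theta_\R\approx A-2A'\;.
\]
A $j$-cube has $2^{j-i}\binom ji$ faces of dimension $i$. Therefore
\[
  \sum_\sigma(\Theta_S-\Theta_\R)^{|\sigma|}\,\Theta_{C_\sigma}\approx\sum_{\sigma'}\big((A-2A')+2A'\big)^{|\sigma'|}B_{\sigma'}\approx\Theta_X\;.
\]
For $z=1$, the part without $\epsilon$ is~\eqref{count}. For $z=-1$, the parts without $\epsilon$ of $\Theta_S-\Theta_\R$ and $\Theta_{C_\sigma}$ are $-1$ and $\chi(C_\sigma)$, and the coefficient of $\epsilon$ gives~\eqref{str f}.
\end{proof}

\subsection{Small eigenvalues}

Let $\eta=\big(\int_0^1e^{2s\phi}\big)^{-1/2}$. On $S$, the harmonic forms are $1$ and $\eta^2e^{2s\phi}dx$, and the second one has integral $1$ and norm $\eta$. For large $s$, the other eigenvalues are $\ge cs$, by the classical harmonic approximation \cite{Witten,Roe}. Let
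\[
  \Lambda(s,t)=\log\eta+\tfrac14(\log t+\gE)\;.
\]

\begin{prop}\label{p:small}
If $s=t^{-2}$ and $t\to0$, then
\begin{gather}
  \log\|\mu\|_{X,t}-\sum_\sigma(-1)^{|\sigma|}\log\|\mu_\sigma\|_{C_\sigma,t}=-\kappa\,\Lambda(s,t)+o(1)\;,\label{large X}\\
  \log\|o\|_{S,t}-\log\|1\|_{\R,t}=-\Lambda(s,t)+o(1)\;.\label{large S}
\end{gather}
\end{prop}

\begin{proof}
Since $st\to\infty$ like a power of $s$, the positive eigenvalues of $S$, $\R$ and the cones contribute $o(1)$ to their heat traces and to~\eqref{cutoff}. The norms of $1$ on $S$ and on $\R$ are asymptotically equal. This gives~\eqref{large S}.

For each $\sigma$, choose a basis of harmonic forms $\gamma$ of $C_\sigma$ that is orthogonal for all $s$; this is possible by~\eqref{gamma}. We can assume that it defines $\mu_\sigma$. The form
\[
  \bigwedge_i\eta^2e^{2s\phi(y_i)}dy_i\wedge\gamma
\]
is harmonic on $S^{|\sigma|}\times C_\sigma$. Multiply it by a fixed cut-off function that is $1$ near the center of $\sigma$ and has small support, and regard the result as a form $v_{\sigma,\gamma}$ on $X$. These forms are asymptotically orthogonal, and
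\[
  \|v_{\sigma,\gamma}\|=\eta^{|\sigma|}\,|\gamma|_{C_\sigma}\,(1+o(1))\;,\qquad\|Dv_{\sigma,\gamma}\|=O(e^{-cs})\,\|v_{\sigma,\gamma}\|\;.
\]
So $\D$ has at least $b=\sum_\sigma\dim\HH_\sigma$ exponentially small eigenvalues. On the other hand, $\Tr e^{-t\D}\to b$ by~\eqref{count}. Hence the remaining eigenvalues satisfy $\sum e^{-t\lambda}\to0$. In particular, they tend to infinity and contribute $o(1)$ to~\eqref{cutoff}. Let $\PP$ be the subcomplex spanned by the first $b$ eigenforms, and $P$ the orthogonal projection onto it. Then $\|Pv_{\sigma,\gamma}-v_{\sigma,\gamma}\|=o(\|v_{\sigma,\gamma}\|)$.

\begin{claim}\label{cl:model}
The forms $e_{\sigma,\gamma}$ of Lemma~\ref{l:model} can be chosen, depending on $s$, so that $\|e_{\sigma,\gamma}-v_{\sigma,\gamma}\|=o(\|v_{\sigma,\gamma}\|)$.
\end{claim}

To prove it, start with
\[
  a_{\sigma,\gamma}=\bigwedge_i3\cdot1_{[1/3,2/3]}(y_i)\,dy_i\wedge\psi_\sigma\gamma\;,
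\]
where $\psi_\sigma$ is a Lipschitz function on $C_\sigma$ that equals $1$ if all $x_j\le\frac13$, and vanishes if some $x_j\ge\frac25$. Lemma~\ref{l:model} gives forms $e^0_{\sigma,\gamma}$, independent of $s$. There is some $0<\epsilon<\frac13$ such that every difference $e^0_{\sigma,\gamma}-a_{\sigma,\gamma}$ vanishes at the points with at most $|\sigma|$ coordinates in $(\epsilon,1-\epsilon)$.

Fix a small $\delta>0$, and let $I=[\frac12-\delta,\frac12+\delta]$ and $I'=[\frac12-\frac\delta2,\frac12+\frac\delta2]$. Define an increasing homeomorphism $p_s$ of $[0,1]$, with $p_s(1-x)=1-p_s(x)$, as follows:
\begin{itemize}
\item it maps $[0,\frac12-\delta]$ linearly onto $[0,\epsilon]$;
\item it maps $[\frac12-\delta,\frac12-\frac\delta2]$ affinely onto $[\epsilon,\frac13]$; and
\item it maps $I'$ onto $[\frac13,\frac23]$, with derivative proportional to $e^{2s\phi}$.
\end{itemize}
Applying $p_s$ to all coordinates, we get a homeomorphism $\Psi_s$ of $X$ that preserves every cube. It is bi-Lipschitz with constant $O(e^{s\delta^2})$, and it lifts to $F$ by parallel transport in the cubes. Set $e_{\sigma,\gamma}=\Psi_s^*e^0_{\sigma,\gamma}$. These forms span a subcomplex. They are of the kind required in Lemma~\ref{l:model}, because $\gamma$ is invariant by dilations.

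Let $j=|\sigma|$. At the points with at most $j$ coordinates in $I$, the form $e_{\sigma,\gamma}$ vanishes, unless all $y_i\in I'$ and all normal coordinates of $\sigma$ are $<\frac12-\delta$. In that region it equals
\[
  \bigwedge_i\frac{e^{2s\phi(y_i)}\,dy_i}{\int_{I'}e^{2s\phi}}\wedge\gamma\;,
\]
which differs from $v_{\sigma,\gamma}$ by $o(\|v_{\sigma,\gamma}\|)$, by Laplace's method. At the points with more than $j$ coordinates in $I$, we have $f\ge(j+1)(\phi(\frac12)-\delta^2/2)$. So the weighted norm of $e_{\sigma,\gamma}$ on that set is
\[
  O\big(e^{K_ns\delta^2-s(j+1)\phi(1/2)}\big)\;,
\]
where $K_n$ depends only on $n$. But $\|v_{\sigma,\gamma}\|$ is at least a power of $s$ times $e^{-sj\phi(1/2)}$. The claim follows by taking $K_n\delta^2<\phi(\frac12)$.

By Claim~\ref{cl:model}, $P:\EE\to\PP$ is an isomorphism of complexes, and the basis $Pe_{\sigma,\gamma}$ is asymptotically orthogonal. Since $P$ induces the identity in cohomology, Lemma~\ref{l:model} shows that $\mu$ corresponds to an element of $\det\PP$ whose $L^2$ norm has logarithm
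\[
  \sum_\sigma(-1)^{|\sigma|}\big(\log|\mu_\sigma|_{C_\sigma}+|\sigma|\,\chi(C_\sigma)\log\eta\big)+o(1)\;.
\]
For a finite dimensional complex, this $L^2$ norm is exactly the norm~\eqref{RS}. The eigenvalues of $\PP$ satisfy $t\lambda\to0$, so $E(t\lambda)=-\log\lambda-\log t-\gE+o(1)$. Therefore $\log\|\mu\|_{X,t}$ is the above expression plus
\[
  \frac12(\log t+\gE)\sum_q(-1)^q\Big(q-\frac n2\Big)\dim\PP^q\;.
\]
Here $\dim\PP^q=\sum_\sigma\dim\HH_\sigma^{q-|\sigma|}$, and
\[
  q-\frac n2=\Big(q-|\sigma|-\frac{\dim C_\sigma}2\Big)+\frac{|\sigma|}2\;.
\]
The terms in parentheses complete the cut-off norms of the cones. The terms $|\sigma|/2$ contribute $-\frac\kappa4(\log t+\gE)$. This is~\eqref{large X}.
\end{proof}

\section{Proof of Theorem~\ref{t:CM}}\label{s:proof CM}

Pass to the barycentric subdivision of $X$; the defect does not change, by Lemma~\ref{l:subdivision}. Identify the simplex of each maximal flag $\sigma_0<\dots<\sigma_n$ with $\{1\ge x_1\ge\dots\ge x_n\ge0\}\subset\R^n$, sending the barycenter of $\sigma_i$ to the sum of the first $i$ standard basis vectors. This defines a piecewise flat metric for which the flags between any two simplices $\sigma\le\sigma'$ fill a unit cube. By Proposition~\ref{p:invariance} and Lemma~\ref{l:subdivision}, it is enough to prove that the defect of this cubical complex vanishes.

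With the notation of Section~\ref{s:cubical}, let
\[
  W(s,t)=\log\|\mu\|_{X,t}-\sum_\sigma(-1)^{|\sigma|}\log\|\mu_\sigma\|_{C_\sigma,t}-\kappa\,\big(\log\|o\|_{S,t}-\log\|1\|_{\R,t}\big)\;,
\]
where all terms are taken with the parameter $s$. By Proposition~\ref{p:small}, $W(t^{-2},t)\to0$ as $t\to0$. By Lemmas~\ref{l:cutoff}-(iii) and~\ref{l:variation cone}, the derivative with respect to $s$ of the logarithm of each cut-off norm is $-\Str(fe^{-t\D})$. Hence $\partial_sW\approx0$ by~\eqref{str f}. Integrating in $s$ from $t^J$ to $t^{-2}$, we obtain
\[
  \lim_{t\to0}W(t^J,t)=0
\]
for every fixed $J>0$.

On $X$ and $S$, we have $|\Str(fe^{-t\D})|\le Kt^{-K}$ for $0\le s\le1$, by Corollary~\ref{c:tame}. Take $J>K$. Then the cut-off norms of $X$ and $S$ with $s=t^J$ can be replaced with those with $s=0$, at the cost of $o(1)$ in $W$. The cut-off norms of the cones and of $\R$ are given by~\eqref{cone expansion}, with $st=t^{J+1}$. So every term of $W(t^J,t)$ has a finite part, and the sum of these finite parts is zero:
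\[
  \log\|\mu\|_X-\sum_\sigma(-1)^{|\sigma|}\log\|\mu_\sigma\|_{C_\sigma}-\kappa\,\big(\log\|o\|_S-\log\|1\|_\R\big)=0\;.
\]
The last term vanishes by Example~\ref{ex:line}. This completes the proof.\qed

\section{Examples}\label{s:examples}

Take $F=\C$ with the standard metric and $d=d_{\max}$. For a cone $C$ whose cohomology is spanned by $1$, write $\iota(C)=\log\|1\|_C$.

\begin{ex}\label{ex:low}
Theorem~\ref{t:local}-(iii) gives the following values:
\begin{itemize}
\item $\iota=-\frac14\log2$ for a half-line;
\item $\iota=\frac14\log(\alpha/2\pi)$ for a plane sector of angle $\alpha$; and
\item $\iota=0$ for the cone over a circle of any length.
\end{itemize}
Moreover $\iota$ is additive for products, by Lemma~\ref{l:cutoff}-(ii). Hence, by~\eqref{unitary}, the Ray-Singer and Reidemeister norms agree on any closed piecewise flat manifold whose normal cones are products of Euclidean spaces and two-dimensional cones.
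\end{ex}

\begin{ex}\label{ex:polygon}
Let $X$ be a convex plane polygon with angles $\alpha_v$, and let $\D_N$ and $\D_D$ be its Neumann and Dirichlet Laplacians on functions. Then~\eqref{unitary} becomes
\[
  \frac{\det'\D_N}{\vol(X)\,\det\D_D}=\prod_v\sqrt{\pi/\alpha_v}\;.
\]
The values for a rectangle, an equilateral triangle and a right isosceles triangle are $4$, $3\sqrt3$ and $4\sqrt2$. They agree with the explicit spectra of these polygons.
\end{ex}

\begin{ex}\label{ex:sphere}
Let $X$ be the double of the right prism over the above polygon, which is a piecewise flat $3$-sphere. Only its vertices contribute to~\eqref{unitary}. There are two of them for each $v$. Their cone is the double of the product of a sector of angle $\alpha_v$ and a half-line.

The forms on that double split into even and odd parts. The odd part is the minimum i.b.c.\ of the product. It contributes nothing, by Lemma~\ref{l:cutoff}-(ii), because both factors are acyclic. The even part is the maximum i.b.c., with the scalar product doubled. So
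\[
  \iota=\tfrac12\log2+\tfrac14\log(\alpha_v/2\pi)-\tfrac14\log2=\tfrac14\log(\alpha_v/\pi)\;,
\]
and therefore
\[
  \frac{\|\cdot\|_X}{\|\cdot\|_R}=\prod_v\sqrt{\alpha_v/\pi}\;.
\]
This is $1/4$ for the double of a cube, and it varies with the angles of the polygon. Thus the Ray-Singer norm of a piecewise flat sphere is not a topological invariant.
\end{ex}

\appendix

\section{Proofs about Hilbert complexes and heat densities}\label{a:proofs}

\begin{proof}[Proof of Lemma~\ref{l:cutoff}]
Let $\theta_\infty=\lim_{t\to\infty}\theta(t)$. The positive eigenvalues cancel in the supertrace, so the factor $q$ can be replaced with $q-\frac m2$ in~\eqref{RS}. Hence
\begin{gather*}
  \Gamma(z)\,\zeta(z)=\int_0^\infty t^{z-1}(\theta(t)-\theta_\infty)\,dt\;,\\
  \log\|\mu\|_t=\log|\mu|-\frac12\int_t^\infty(\theta(u)-\theta_\infty)\,\frac{du}u+\frac12\,\theta_\infty(\log t+\gE)\;.
\end{gather*}
The first formula gives the continuation of $\zeta$. Since $1/\Gamma(z)=z+\gE z^2+O(z^3)$, it also shows that $\zeta'(0)$ is the finite part of $\int_t^\infty(\theta-\theta_\infty)\,du/u-\theta_\infty(\log t+\gE)$. This proves (i).

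The two sides of (ii) have the same derivative in $t$, because $N-\frac m2$ is additive and $\Str e^{-t\D}=\chi$. Their difference tends to zero as $t\to\infty$.

For (iii), note that, up to a term independent of $u$,
\[
  \log\|\mu\|_t=\log|\mu|+\frac12\sum_q(-1)^q\sum_\lambda E(t\lambda)\;,
\]
where $\lambda$ now runs in the eigenvalues on coexact $q$-forms. These are the min-max values of $\|dv\|^2/\operatorname{dist}(v,\ker d)^2$. So their logarithms are locally Lipschitz in $u$, uniformly in $\lambda$, and the series can be differentiated term by term.

Their inverses are the eigenvalues of the compact operator $d^{-1}(d^{-1})^*$ on the quotient by $\ker d$, which depends smoothly on $u$. By first order perturbation theory, the sum of the derivatives of $\log\lambda$ over an eigenspace is
\[
  \sum_v\big(\lambda^{-1}\langle Q\,dv,dv\rangle-\langle Qv,v\rangle\big)\;,
\]
where $v$ runs in an orthonormal basis. Finally, the harmonic norm is a quotient norm, so $2\,\partial_u\log|\mu|$ is the supertrace of the compression of $Q$ to $\ker\D$. Adding these terms and using $E'(x)=-e^{-x}/x$, we get (iii).
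\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:locality}]
Work in the unweighted picture, and write $D_s$ for the perturbed operator. For a bounded $1$-Lipschitz function $\psi$ and $a>0$, the operator $e^{a\psi}D_se^{-a\psi}-D_s$ has norm $\le a$. Hence $\|e^{a\psi}e^{i\xi D_s}e^{-a\psi}\|\le e^{a|\xi|}$. Letting $a\to\infty$, we see that $e^{i\xi D_s}$ has propagation speed at most one.

To prove (i), let $R_s=(D_s+i)^{-1}$, and let $\psi$ be a Lipschitz cut-off function supported in $\{\rho\le2R\}$, with $R\ge1$. We have $|D_s-D_1|\le\rho$. So $\psi R_s$ maps $L^2$ into $\dom D_1$ with norm $O(R)$. By Corollary~\ref{c:tame}, it has norm $O(R)$ in a fixed Schatten class, and so does $R_s\psi$. If $\psi'$ is another such function with $\psi'=1$ on the support of $\psi$, then
\[
  \psi R_s^j=R_s\psi'\big(\psi\,\psi'R_s^{j-1}+[D,\psi]\,\psi'R_s^{j-1}R_s\big)\;.
\]
By induction and H\"older's inequality, $\psi R_s^j$ is of trace class for $j$ large, with norm bounded by a polynomial in $R$. This gives the first assertion.

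By Duhamel's formula and finite propagation speed,
\[
  \big\|(e^{i\xi D_s}-e^{i\xi D_0})\,1_{\{\rho\le R\}}\big\|\le s\,|\xi|\,(R+|\xi|)\;.
\]
So $e^{-D_s^2/2}\,1_{\{\rho\le R\}}$ converges in the operator norm as $s\to0$. It is bounded in the trace norm, so it also converges in the Hilbert-Schmidt norm. This gives the convergence of the densities.

For (ii), we use the method of \cite{CGT}. Cutting off the Fourier transform, write $e^{-t\lambda^2}=g_1(\lambda)+g_2(\lambda)$, where $\hat g_1$ is supported in $(-r,r)$ and
\[
  |g_2(\lambda)|\le K_j\,e^{-cr^2/t}(1+t\lambda^2)^{-j}\;.
\]
The domains are local, so the two wave groups agree for $|\xi|<r$ on the forms supported in the support of $w$. Hence the densities of $g_1(D)$ and $g_1(D')$ agree there. The density of $g_2(D)$ is bounded pointwise by a constant times $e^{-cr^2/t}$ times the trace of the density of $(1+t\D)^{-j}$, and similarly for $D'$.
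\end{proof}

\begin{thebibliography}{99}

\bibitem{ARS} P.~Albin, F.~Rochon and D.~Sher, \emph{A Cheeger-M\"uller theorem for manifolds with wedge singularities}, Anal. PDE \textbf{15} (2022).

\bibitem{AC2} J.A.~\'Alvarez L\'opez and M.~Calaza, \emph{Embedding theorems for the Dunkl harmonic oscillator on the line}, SIGMA \textbf{10} (2014), paper 004.

\bibitem{AC} J.A.~\'Alvarez L\'opez and M.~Calaza, \emph{Witten's perturbation on strata}, Asian J. Math. \textbf{21} (2017). Section numbers refer to the arXiv version.

\bibitem{BZ} J.-M.~Bismut and W.~Zhang, \emph{An extension of a theorem by Cheeger and M\"uller}, Ast\'erisque \textbf{205} (1992).

\bibitem{Braverman} M.~Braverman, \emph{New proof of the Cheeger-M\"uller theorem}, Ann. Global Anal. Geom. \textbf{23} (2003), 77--92.

\bibitem{BL} J.~Br\"uning and M.~Lesch, \emph{Hilbert complexes}, J. Funct. Anal. \textbf{108} (1992), 88--132.

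\bibitem{BM} J.~Br\"uning and X.~Ma, \emph{An anomaly formula for Ray-Singer metrics on manifolds with boundary}, Geom. Funct. Anal. \textbf{16} (2006), 767--837.

\bibitem{BFK} D.~Burghelea, L.~Friedlander and T.~Kappeler, \emph{Asymptotic expansion of the Witten deformation of the analytic torsion}, J. Funct. Anal. \textbf{137} (1996), 320--363.

\bibitem{Cheeger1979} J.~Cheeger, \emph{Analytic torsion and the heat equation}, Ann. of Math. \textbf{109} (1979), 259--322.

\bibitem{Cheeger1980} J.~Cheeger, \emph{On the Hodge theory of Riemannian pseudomanifolds}, Proc. Sympos. Pure Math. \textbf{36}, Amer. Math. Soc., 1980, 91--146.

\bibitem{Cheeger1983} J.~Cheeger, \emph{Spectral geometry of singular Riemannian spaces}, J. Differential Geom. \textbf{18} (1983), 575--657.

\bibitem{CGM} J.~Cheeger, M.~Goresky and R.~MacPherson, \emph{$L^2$-cohomology and intersection homology of singular algebraic varieties}, Ann. of Math. Stud. \textbf{102}, Princeton Univ. Press, 1982, 303--340.

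\bibitem{CGT} J.~Cheeger, M.~Gromov and M.~Taylor, \emph{Finite propagation speed, kernel estimates for functions of the Laplace operator, and the geometry of complete Riemannian manifolds}, J. Differential Geom. \textbf{17} (1982), 15--53.

\bibitem{Dar} A.~Dar, \emph{Intersection R-torsion and analytic torsion for pseudomanifolds}, Math. Z. \textbf{194} (1987), 193--216.

\bibitem{HS} L.~Hartmann and M.~Spreafico, \emph{The analytic torsion of a cone over an odd dimensional manifold}, J. Geom. Phys. \textbf{61} (2011), 624--657.

\bibitem{KM} F.~Knudsen and D.~Mumford, \emph{The projectivity of the moduli space of stable curves. I}, Math. Scand. \textbf{39} (1976), 19--55.

\bibitem{Lesch} M.~Lesch, \emph{A gluing formula for the analytic torsion on singular spaces}, Anal. PDE \textbf{6} (2013), 221--256.

\bibitem{LR} J.~Lott and M.~Rothenberg, \emph{Analytic torsion for group actions}, J. Differential Geom. \textbf{34} (1991), 431--481.

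\bibitem{Luck} W.~L\"uck, \emph{Analytic and topological torsion for manifolds with boundary and symmetry}, J. Differential Geom. \textbf{37} (1993), 263--322.

\bibitem{Ludwig} U.~Ludwig, \emph{An extension of a theorem by Cheeger and M\"uller to spaces with isolated conical singularities}, Duke Math. J. \textbf{169} (2020).

\bibitem{MV} R.~Mazzeo and B.~Vertman, \emph{Analytic torsion on manifolds with edges}, Adv. Math. \textbf{231} (2012), 1000--1040.

\bibitem{Muller1978} W.~M\"uller, \emph{Analytic torsion and R-torsion of Riemannian manifolds}, Adv. Math. \textbf{28} (1978), 233--305.

\bibitem{Muller1993} W.~M\"uller, \emph{Analytic torsion and R-torsion for unimodular representations}, J. Amer. Math. Soc. \textbf{6} (1993), 721--753.

\bibitem{RaySinger} D.B.~Ray and I.M.~Singer, \emph{R-torsion and the Laplacian on Riemannian manifolds}, Adv. Math. \textbf{7} (1971), 145--210.

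\bibitem{Roe} J.~Roe, \emph{Elliptic operators, topology and asymptotic methods}, 2nd ed., Longman, 1998.

\bibitem{Vertman} B.~Vertman, \emph{Analytic torsion of a bounded generalized cone}, Comm. Math. Phys. \textbf{290} (2009), 813--860.

\bibitem{Witten} E.~Witten, \emph{Supersymmetry and Morse theory}, J. Differential Geom. \textbf{17} (1982), 661--692.

\end{thebibliography}

\end{document}
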